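\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\ef}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Prescribed anisotropic mean curvature]{Closed hypersurfaces of prescribed anisotropic mean curvature for non-even integrands}
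\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed Riemannian manifold of dimension $n\geq3$ contains a closed, almost embedded hypersurface of prescribed anisotropic mean curvature. The elliptic integrand need not be even, and the prescribing function is an arbitrary smooth function. The singular set has zero $(n-3)$-dimensional measure, and so is empty when $n=3$. The hypersurface is a limit-interface of an anisotropic Allen-Cahn equation. The main point is that a Morse index bound forces each of two colliding sheets to satisfy its own equation. This is a counterpart, for self-contact, of a theorem of Li, Parise and Sarnataro on contact with the boundary.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $(M^n,g)$ be a closed connected Riemannian manifold with $n\geq3$. An \emph{elliptic integrand} is a function $F$ on $T^*M$ which is positively $1$-homogeneous on the fibres and, away from the zero section, is smooth and positive with $\partial_p^2(F^2)>0$. It is \emph{even} if $F(x,-p)=F(x,p)$. Given $F$ and $h\in C^\infty(M)$, consider the functional
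\[
\Omega\longmapsto\int_{\partial\Omega}F(x,\nu)\,d\Hc^{n-1}-\int_\Omega h\,dv_g,
\]
where $\nu$ is the inner unit conormal. Its Euler-Lagrange equation is
\begin{equation}\label{E:PMC}
H_F=h,\qquad\text{where } H_F:=-\Div F_p(x,\nu).
\end{equation}
The aim of this paper is to find a closed solution of \eqref{E:PMC} with no further assumption on $F$ or $h$.

\subsection{Background and motivations}

\subsubsection{Anisotropic min-max theory}
For the area integrand and $h=0$, closed solutions were found by Almgren, Pitts \cite{Pit81} and Schoen-Simon \cite{SS81}, and by Guaraco \cite{Gua18} through the Allen-Cahn equation. Allard \cite{All83} conjectured that they exist for anisotropic integrands too, although these have no monotonicity formula. For even $F$ and constant $h$, this was proved by De Philippis-De Rosa \cite{DD24} when $n=3$, up to one singular point, and by De Philippis-De Rosa-Li \cite{DDL24} in all dimensions, up to an $\Hc^{n-3}$-null set. De Rosa-Pigati \cite{DP25} developed the Allen-Cahn approach for even $F$ and $h=0$. They obtained a stationary integral varifold and left its regularity open. See also the recent work of Jiao-Zou \cite{JZ26} on surfaces of prescribed anisotropic mean curvature.

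Non-even integrands describe crystals without a centre of symmetry and perimeters in non-reversible Finsler manifolds. The theory of minimizers \cite{SSA77} covers them, but to our knowledge no min-max theory does.

\subsubsection{Colliding sheets}
When $F$ is not even, or $h\neq0$, two nearby sheets with opposite coorientations solve different equations. No maximum principle keeps them apart. If they collapse onto one hypersurface, stationarity of the pair only says that this hypersurface is minimal for $F(x,p)+F(x,-p)$, and \eqref{E:PMC} is lost. Such hidden interfaces do occur in phase transition models \cite{Sch97}. Already for the area integrand, collapsing sheets are the reason why Zhou-Zhu \cite{ZZ20} take $h$ generic and Bellettini-Wickramasekera \cite{BW20} take $h\geq0$.

\begin{question}\label{Q:main}
Does \eqref{E:PMC} have a closed solution for every elliptic integrand $F$ and every $h\in C^\infty(M)$?
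\end{question}

\subsubsection{Stability and contact}
Li, Parise and Sarnataro \cite{LPS26} studied a related collision, between an isotropic Allen-Cahn interface and the boundary of the domain. In general the boundary can hold a non-minimal interface in place. They passed the stability inequality to the limit, obtained a curvature varifold, and proved that a stable limit-interface satisfies its own equation even where it touches the boundary. We apply this idea with a second sheet in place of the boundary.

\subsection{Main results}
A cooriented immersed hypersurface is \emph{almost embedded} if, near each point of its image, it consists either of one embedded disc, or of two oppositely cooriented embedded discs each lying weakly on one side of the other. The answer to Question \ref{Q:main} is affirmative.

\begin{theorem}\label{T:existence}
Let $F$ be an elliptic integrand on $M$ and let $h\in C^\infty(M)$. There are a closed set $Z\subset M$ with $\Hc^{n-3}(Z)=0$ and a non-empty, smooth, cooriented hypersurface $\Sigma$ of finite area, properly immersed and almost embedded in $M\setminus Z$, on which $H_F=h$. If $n=3$, then $\Sigma$ is a smooth closed surface.
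\end{theorem}

\begin{remark}
The bound on $Z$ is the one obtained in \cite{DDL24} for even $F$ and constant $h$, and in \cite{SSA77} for minimizers. Minimizers can be singular when $n=4$ \cite{Mor90}. We do not claim that $\Sigma$ is embedded.
\end{remark}

Put $S(t)=\frac34(1-t^2)$ and $\Phi(t)=\int_{-1}^tS$, so that $\Phi(1)=1$. We work with the energy
\begin{equation}\label{E:energy}
E_\ep(u)=\int_M\Big(\frac\ep2F(x,du)^2+\frac{S(u)^2}{2\ep}-h\,\Phi(u)\Big)dv_g.
\end{equation}
A \emph{solution} is a weak solution $u\in H^1(M;[-1,1])$ of
\begin{equation}\label{E:AC}
\ep\Div\big(FF_p(x,du)\big)=\ep^{-1}S(u)S'(u)-hS(u).
\end{equation}
The Morse index and the oriented varifolds $V^u$ and $|\Sigma|$ are defined in Section \ref{S:prelim}.

\begin{theorem}\label{T:limit}
Let $\ep_i\to0$, and let $u_i$ be solutions with $E_{\ep_i}(u_i)\leq E_0$ and Morse index at most $I$. Along a subsequence, $V^{u_i}\to V$ and $\Phi(u_i)\to\one_\Omega$ in $L^1$ for some $V$ and $\Omega$, and there is a closed set $Z$ with $\|V\|(Z)=0$ such that:
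\begin{enumerate}
\item $V=\theta|\Sigma|$, where $\Sigma$ is a smooth cooriented hypersurface, properly immersed and almost embedded in $M\setminus Z$, and $\theta:\Sigma\to\mathbb N$ is locally constant. Every sheet of $\Sigma$ satisfies $H_F=h$.
\item $E_{\ep_i}(u_i)\to\int_\Sigma\theta F(x,\nu)-\int_\Omega h$.
\item $\Hc^{n-3}(Z\setminus\Sc)=0$ for a set $\Sc$ of at most $I$ points.
\item If $n=3$ and $\|V\|(B_r(x))=O(r^2)$ as $r\to0$, then $x\notin Z$.
\end{enumerate}
\end{theorem}

Assertion (1) has the following immediate consequence, which is parallel to the result of \cite{LPS26} on boundary concentration.

\begin{corollary}
If solutions of bounded energy converge to a varifold containing a smooth cooriented sheet on which $H_F\not\equiv h$, then their Morse index tends to infinity.
\end{corollary}

\subsection{Main ideas and key challenges}

\subsubsection{The force between two sheets}
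As in \cite{LPS26}, which builds on \cite{SZ98,PT98,Ton05}, stability bounds the curvature of the level sets in $L^2$, and the limit is a curvature varifold with an ambient stability inequality. We keep track of orientations. The force on a sheet is the jump of the discrepancy function across it. We control it by a trace inequality on level sets, which replaces the boundary trace inequality used in \cite{LPS26}. This shows that the discrepancy is asymptotically non-positive on both sides of each sheet. Stability, tested with $S(u)$, gives the opposite sign for its average, so the force vanishes. Related isotropic estimates for the discrepancy of stable solutions appear in \cite{LLWWWW26}.

\subsubsection{Regularity without monotonicity}
In the isotropic case one excludes classical tangent cones \cite{TW12,LPS26} and then applies the theory of Wickramasekera \cite{Wic14}. Neither tangent cones nor that theory is available here. The exclusion argument uses that planar slices of a level set cannot cross and can hardly turn. We convert it into the inequality
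\begin{equation}\label{E:two-point}
|P(x)-P(y)|^2\leq|x-y|\,\big(K(x)+K(y)\big),\qquad K\in L^2,
\end{equation}
for the tangent planes $P$ of the limit. This is a geometric version of Glaeser's inequality \cite{Gla63}, written in the pointwise form of Haj\l asz \cite{Haj96}. By a commutator estimate in the spirit of \cite{DL89}, it allows functions of $P$ to be used in the ambient stability inequality. We can then prove a tilt inequality of the type in \cite{SS81,All83} and run Bellettini's De Giorgi iteration \cite{Bel25}, with no prior knowledge of the singular set and no upper density bound.

\subsubsection{The last singular point}
When $n=3$, an area bound is needed at the point where the index may concentrate. We show that either there is a non-trivial stable solution, or the mountain pass solution satisfies this bound. This dichotomy, which is in the spirit of \cite{GG18}, takes the place of the nested sweepouts of \cite{DDL24}.

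\subsection{Organization of the paper}
Section \ref{S:prelim} fixes notation. Section \ref{S:varifolds} proves a regularity theorem for a class of oriented varifolds. Section \ref{S:AC} shows that stable limit-interfaces belong to this class and proves Theorem \ref{T:limit}. Theorem \ref{T:existence} is proved in Section \ref{S:minmax}.

\section{Definitions, Notations and Preliminaries}\label{S:prelim}

\subsection{Local coordinates}
We set $N=n-1$ and $G=F^2/2$. We use charts in which $dv_g=dx$, obtained by replacing $x_1$ with an $x_1$-primitive of $\sqrt{\det g}$. In such a chart our functionals are Euclidean ones with an $x$-dependent integrand, and lengths, normals and curvatures are Euclidean. The letter $U$ denotes an open set with compact closure in a chart, and $x=(x',x_n)$. For $\nu\in\Sph$ let
\[
P=I-\nu\otimes\nu,\qquad X=F_p(x,\nu),\qquad\Psi=F_{pp}(x,\nu),\qquad a=G_{pp}(x,\nu)=X\otimes X+F\Psi.
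\]
Then $X\cdot\nu=F$ and $\Psi=P\Psi P\geq cP$. For a matrix $A$ put $q(A)=\tr(A\Psi A^T)\geq0$. A hypersurface with normal $\nu$ and second fundamental form $A=\nabla\nu$ satisfies \eqref{E:PMC} if and only if
\begin{equation}\label{E:trace}
\tr(\Psi A)+\textstyle\sum_jF_{p_jx_j}(x,\nu)+h=0.
\end{equation}
We write $D$ for the full derivative and $\nabla$ for the tangential one. Constants $c,C$ may depend on $M$, $F$, $h$, the chart and fixed test functions, but never on $\ep$.

\subsection{Oriented varifolds}
An \emph{oriented varifold} is a finite measure $V$ on the unit cotangent bundle. We let it act on positively $1$-homogeneous functions, so that in a chart it is also a measure on $U\times\Sph$. For a function $u$ and a cooriented hypersurface $\Sigma$ we set
\[
V^u(\varphi)=\int S(u)\,\varphi(x,du)\,dv_g,\qquad|\Sigma|(\varphi)=\int_\Sigma\varphi(x,\nu)\,d\Hc^N.
\]
The weight $\mu=\|V\|$ is the projection of $V$ to the base. We call $V$ \emph{integral} if it is carried by the pairs $(x,\pm\nu(x))$ over an $N$-rectifiable set with normal $\nu(x)$, with integer densities $\theta_\pm(x)\geq0$. In this case a function which is even in $\nu$, such as $P$, is $\mu$-a.e.\ a function of $x$ alone.

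\subsection{Solutions and their index}
We always take $\ep$ small. By standard theory \cite{Tol84,GT}, a solution lies in $C^{1,\alpha}\cap W^{2,2}$, is smooth where $du\neq0$, and satisfies $\ep|du|\leq C$. By Harnack's inequality, $|u|<1$ unless $u\equiv\pm1$.

In general $G$ is not twice differentiable at $p=0$. Fix $\Lambda$ with $G_{pp}\leq\Lambda g^{-1}$. Put $a=G_{pp}(x,du)$ where $du\neq0$, and $a=\Lambda g^{-1}$ elsewhere. The \emph{Morse index} of $u$ is the index on $H^1(M)$ of
\[
Q_u(\phi)=\int\ep\,a(d\phi,d\phi)+\big(\ep^{-1}(SS')'(u)-hS'(u)\big)\phi^2.
\]
We say that $u$ is \emph{stable in $U$} if $Q_u\geq0$ on $H^1_0(U)$.

\section{Oriented curvature varifolds without crossings}\label{S:varifolds}

Suppose that $A\in L^2(V)$ is a field of symmetric matrices with $A\nu=0$. For $\varphi\in C^1(U\times\Sph)$ we write $\nabla\varphi=PD_x\varphi+AD_\nu\varphi$.

\begin{definition}
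An integral oriented varifold $V$ is \emph{admissible} in $U$ if there are such an $A$, a constant $C_0$ and a function $K\in L^2(\mu)$ with the following properties.
\begin{itemize}
\item[(V1)] $\int\big(\nabla\varphi-\varphi(\tr A)\nu\big)\,dV=0$ for all $\varphi\in C^1_c(U\times\Sph)$.
\item[(V2)] Equation \eqref{E:trace} holds $V$-a.e.
\item[(V3)] For all $\psi\in C^\infty_c(U)$,
\[
\int q(A)\psi^2\,dV\leq\int\Psi(\nabla\psi,\nabla\psi)+C_0\big(|\psi||\nabla\psi|+\psi^2\big)\,dV.
\]
\item[(V4)] Inequality \eqref{E:two-point} holds for all $x,y$ in a set of full $\mu$-measure.
\end{itemize}
\end{definition}

Condition (V1) is the oriented form of Hutchinson's definition \cite{Hut86}. It determines $A$: test with $\zeta(x)\alpha(\nu)$, and note that the $1$-jets of $\alpha$ at $\pm\nu(x)$ are arbitrary. Applying (V1) to $\varphi\nu_k$ and antisymmetrizing gives
\begin{equation}\label{E:stokes}
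\int(\nu_j\nabla_k\varphi-\nu_k\nabla_j\varphi)\,dV=0.
\end{equation}

\begin{theorem}[Regularity]\label{T:regularity}
Let $V$ be admissible in $U$. There is a relatively closed $Z\subset U$ with $\Hc^{N-2}(Z)=0$ such that, near each point of $U\setminus Z$,
\begin{equation}\label{E:structure}
V=\theta_+|\Gamma_+|+\theta_-|\Gamma_-|.
\end{equation}
Here $\theta_\pm\geq0$ are integers, and $\Gamma_\pm$ are smooth graphs over the same hyperplane, cooriented upwards and downwards respectively, with $H_F=h$.
\end{theorem}

\subsection{The two-point inequality}
We first explain where (V4) comes from. An immersed hypersurface has \emph{no crossings} if its tangent planes agree at any two points with the same image.

\begin{lemma}\label{L:two-point}
Let $\Sigma$ be a smooth immersed hypersurface in $\R^n$ with no crossings. Let $\chi\in C^1_c(\Sigma;[0,1])$ and $\kappa=|A|+|\nabla\chi|$. There is a Borel function $K$ with $\|K\|_{L^2(\Sigma)}\leq C(n)\|\kappa\|_{L^2(\Sigma)}$ such that \eqref{E:two-point} holds on $\{\chi=1\}$.
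\end{lemma}

\begin{proof}
There is a finite set of directions such that any two lines both make an angle at most $\pi/3$ with one of them. It therefore suffices to treat pairs of points at which $|\nu_n|\geq1/2$.

On $O=\{|\nu_n|>1/4\}$ the projection to $\R^N$ is a local diffeomorphism, and $\Sigma$ has slope $\sigma=-\nu'/\nu_n$. For a unit vector $v\in\R^N$, let $T^v_t$ be the local flow on $O$ of the lift of $v$. For $f\geq0$ put
\[
\Mc_vf(x)=\sup_{t>0}\frac1t\int_{-t}^tf(T^v_sx)\,ds,
\]
where the integrand is zero when the flow is undefined. Let $\Mc f$ be the average of $\Mc_vf$ over $v$. The flow preserves $|\nu_n|\,d\Hc^N$, and $x'\cdot v$ increases along it with unit speed. Thus $O$ splits into countably many invariant Borel sets, each parametrized by a cross-section and by time. The Hardy-Littlewood theorem on each orbit shows that $\Mc_v$, and hence $\Mc$, is bounded on $L^2(O)$.

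For $j=0,1,2$ consider the compact sets $O_j=\{\chi\geq1-\frac j{10},\ |\nu_n|\geq\frac12-\frac j{10}\}\subset O$. Along an orbit, $\chi$, $\nu$ and $\sigma$ vary with speed at most $C\kappa$. So, for some $c_0(n)>0$:
\begin{itemize}
\item[$(*)$] If $x\in O_j$, $j\leq1$ and $t_0\Mc_v\kappa(x)\leq c_0$, then $T^v_tx$ exists and lies in $O_{j+1}$ for $|t|\leq t_0$, and $|\sigma(T_t^vx)-\sigma(x)|\leq Ct_0\Mc_v\kappa(x)$.
\end{itemize}

\emph{Step 1: Points on a vertical line.} Let $x,y\in O_1$ with $x'=y'$. Put $r=|x-y|$, $\vartheta=|\sigma(x)-\sigma(y)|\leq8$ and $k=\Mc\kappa(x)+\Mc\kappa(y)$. We claim that $\vartheta^2\leq C_1rk$ for a large $C_1(n)$. We may assume $r>0$. A fixed proportion of the directions $v$ satisfy $|(\sigma(x)-\sigma(y))\cdot v|\geq\vartheta/2$, so one of them has $\Mc_v\kappa(x)+\Mc_v\kappa(y)\leq Ck$.

If the claim fails, then by $(*)$ both orbits exist for $|t|\leq4r/\vartheta$, and the slope changes by at most $\vartheta/8$ along each. The difference of their heights starts at $\pm r$, and its derivative has modulus at least $\vartheta/4$. It therefore vanishes at some time, at which the slopes differ. This is a crossing, and the claim follows.

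\emph{Step 2: General points.} Let $x,y\in O_0$ and $r=|x-y|>0$. Put $K_0=\Mc\kappa+\Mc\Mc\kappa$ and $k=K_0(x)+K_0(y)$. We prove $|\sigma(x)-\sigma(y)|^2\leq Crk$, for which we may assume that $rk$ is small. For $z=x'+tv$ with $t>0$ write $x_z=T^v_tx$, and define $y_z$ similarly. In polar coordinates, the average of $\Mc_v\kappa(x)+\Mc\kappa(x_z)$ over $|z-x'|<2r$ is at most $CK_0(x)$. The same holds for $y$. Hence there is $z$ with $|z-x'|<r$ for which all four terms are at most $Ck$.

By $(*)$, the points $x_z,y_z$ exist and lie in $O_1$, and their slopes differ from those at $x,y$ by at most $Crk\leq C\sqrt{rk}$. Since $|x_z-y_z|\leq Cr$, Step 1 finishes the proof.
\end{proof}

\begin{corollary}\label{C:two-point}
Let $(\Sigma_i,\chi_i)$ be as in Lemma \ref{L:two-point}, with $\|\kappa_i\|_{L^2}\leq C$. If the varifolds of the sets $\{\chi_i=1\}$ converge in $U$ to an integral $V$, then $V$ satisfies \textup{(V4)}.
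\end{corollary}

\begin{proof}
Push the area measure of $\{\chi_i=1\}$ forward by $(x,P,K_i)$. A subsequence converges to a measure in the variables $(x,P,k)$ which projects to $\mu$ and for which $k$ is square integrable. Any two points of its support satisfy $|P_1-P_2|^2\leq|x_1-x_2|(k_1+k_2)$. Let $K(x)$ be the conditional mean of $k$ given $x$.
\end{proof}

\subsection{Functions of the tangent plane}
From now on $V$ is admissible. Let $\bar A\in L^2(\mu)$ be the mean of $|A|$ over the fibre at $x$. By (V1), the underlying unoriented varifold has mean curvature at most $C\bar A$. The Michael-Simon inequality \cite[Theorem 18.6]{Sim83} gives
\begin{equation}\label{E:sobolev}
\|\psi\|_{L^{N/(N-1)}(\mu)}\leq C\int|\nabla\psi|+|A||\psi|\,dV,\qquad\psi\in C^1_c(U).
\end{equation}
Apply this to the square of a cutoff and use (V3). The ratio $\vartheta(r)=r^{-N}\mu(B_r(x))$ then satisfies $\vartheta(r/2)\leq C\vartheta(r)^{N/(N-1)}$. If it were small at one scale, it would tend to zero. Hence, for $\mu$-a.e.\ $x$,
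\begin{equation}\label{E:density}
\mu(B_r(x))\geq cr^N\qquad\text{whenever } r\leq1\text{ and }B_r(x)\subset U.
\end{equation}

\begin{proposition}[Approximation]\label{P:approx}
If $\varphi\in C^1_c(U\times\Sph)$ is even in $\nu$, there are $\psi_j\in C^\infty_c(U)$ with $\psi_j\to\varphi$ and $\nabla\psi_j\to\nabla\varphi$ in $L^2(V)$. In particular, \textup{(V3)} and \eqref{E:sobolev} hold for $\psi=\varphi$.
\end{proposition}

\begin{proof}
Regard $\varphi$ as a function of $x$. By (V4),
\begin{equation}\label{E:holder}
|P(x)-P(y)|^2+|\varphi(x)-\varphi(y)|^2\leq C|x-y|\big(1+K(x)+K(y)\big).
\end{equation}
Take cutoffs $\zeta_1,\zeta\in C^\infty_c(U;[0,1])$ with $\zeta_1\varphi=\varphi$ and $\zeta=1$ near $\spt\zeta_1$. Put $L=(1+|x-y|^2/r^2)^{1/2}$ and
\[
\Theta_r(x)=\int e^{-L}\zeta\,d\mu(y),\qquad\langle f\rangle=\frac1{\Theta_r(x)}\int f\,e^{-L}\zeta\,d\mu(y),\qquad\varphi_r(x)=\langle\varphi\rangle.
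\]
Let $\mathcal N$ be the centred maximal function of $1+K+\bar A$ with respect to $\zeta\mu$. By the Besicovitch covering theorem, $\mathcal N\in L^2(\zeta\mu)$.

Fix a $\mu$-typical $x\in\spt\zeta_1$ and a unit vector $v$ tangent at $x$. Then
\[
\partial_v\varphi_r(x)=-\frac1{\Theta_r(x)}\int(v\cdot D_ye^{-L})\,\big(\varphi(y)-\varphi_r(x)\big)\,\zeta\,d\mu(y).
\]
Split $v=P(y)v+(P(x)-P(y))v$. In the first part we integrate by parts using (V1). The result is at most $C\langle1+\bar A\rangle$ for small $r$, because the term with $D\zeta$ is $O(r^{-N}e^{-c/r})$ by \eqref{E:density}. Since $|D_yL|\leq1/r$, the second part is at most
\[
r^{-1}\big\langle|P-P(x)|^2\big\rangle^{1/2}\big\langle|\varphi-\varphi(x)|^2\big\rangle^{1/2}\leq C\big\langle L\,(1+K(x)+K)\big\rangle,
\]
by \eqref{E:holder}. The kernels $e^{-L}$ and $Le^{-L}$ are radially decreasing. It follows that
\[
|\nabla\varphi_r|+r^{-1}|\varphi_r-\varphi|^2\leq C\mathcal N\langle L\rangle.
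\]

The measure $\mu$ is not known to be doubling, so we average over scales. We have $r\partial_r\log\Theta_r=\langle L-L^{-1}\rangle\geq\langle L\rangle-1$. By \eqref{E:density},
\[
\int_{\delta^2}^\delta\langle L\rangle\frac{dr}r\leq|\log\delta|+\log\frac{\Theta_\delta}{\Theta_{\delta^2}}\leq C|\log\delta|.
\]
Therefore $\psi_\delta=\zeta_1|\log\delta|^{-1}\int_{\delta^2}^\delta\varphi_r\,dr/r$ converges to $\varphi$ in $L^2$ as $\delta\to0$, and $|\nabla\psi_\delta|\leq C\mathcal N$. Applying (V1) to $(\psi_\delta-\varphi)\phi$, for arbitrary $\phi\in C^1_c(U\times\Sph)$, shows that $\nabla\psi_\delta\to\nabla\varphi$ weakly in $L^2(V)$. Suitable convex combinations converge strongly.
\end{proof}

\subsection{The tilt estimate}

\begin{lemma}[Jacobi equation]\label{L:jacobi}
If $\phi\in C^1_c(U\times\Sph)$ is odd in $\nu$, then for each $j$,
\[
\Big|\int\Psi(\nabla\nu_j,\nabla\phi)-q(A)\nu_j\phi\,dV\Big|\leq C\int(1+|A|)|\phi|\,dV.
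\]
\end{lemma}

\begin{proof}
Let $\alpha\in C^1(\overline U\times\Sph)$ and $\beta\in C^\infty_c(U)$. Apply \eqref{E:stokes} to $\alpha\,\partial_l\beta$ and sum cyclically over $(l,j,k)$. The second derivatives of $\beta$ cancel, leaving
\[
\int(\nu\wedge\nabla\alpha\wedge\nabla\beta)_{ljk}\,dV=0.
\]
By Proposition \ref{P:approx}, this also holds for the even function $\beta=\phi\nu_l$. Take $\alpha=X_k$ and sum over $k$ and $l$. Put $B_{jk}=\nabla_jX_k$, so that $B=A\Psi+R$ for a smooth matrix $R(x,\nu)$. We have $B^T\nu=0$ and $B\nu=R\nu$. By (V2), $\tr B$ agrees $V$-a.e.\ with a smooth function of $(x,\nu)$. Expanding the determinant with $\nabla_j\beta=\nu_l\nabla_j\phi+\phi A_{jl}$ gives
\[
\int(B\nabla\phi)_j-(\tr B)\nabla_j\phi-\nu_j\phi\tr(BA)\,dV=O\Big(\int|A||\phi|\,dV\Big).
\]
Now $(A\Psi\nabla\phi)_j=\Psi(\nabla\nu_j,\nabla\phi)$ and $\tr(BA)=q(A)+O(|A|)$. The other terms containing $\nabla\phi$ have smooth coefficients, and we integrate them by parts using (V1).
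\end{proof}

Let $\varrho=|\nu'|$ be the tilt from the horizontal hyperplane.

\begin{proposition}\label{P:tilt}
There are $d\in(0,\frac1{10}]$ and $\delta_0>0$, independent of the choice of horizontal hyperplane, with the following property. If $B_r(x_0)\subset U$, $r\leq1$ and $\mu(B_r(x_0)\cap\{\varrho>d/2\})\leq\delta_0r^N$, then $\varrho\leq d$ a.e.\ in $B_{r/2}(x_0)$.
\end{proposition}

\begin{proof}
Rescaling does not increase the constants, so we assume $B_r(x_0)=B_1$.

\emph{Step 1: A Caccioppoli inequality.} Let $0<\ell\leq d$, $f=(\varrho-\ell)_+$, $\omega=\nu'/\varrho$ and $\zeta\in C^\infty_c(B_1)$. We use $f$ as a test function, with $\nabla f=\one_{\{\varrho>\ell\}}\nabla\varrho$. This is justified by smoothing $t\mapsto(t-\ell)_+$ and dominated convergence. Apply Lemma \ref{L:jacobi} to $\phi=\zeta^2f\omega_j$ and sum over $j\leq N$. Since $\nabla\nu_j=\omega_j\nabla\varrho+\varrho\nabla\omega_j$, we get
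\[
\int\Psi\big(\nabla f,\nabla(\zeta^2f)\big)+\zeta^2f\varrho\Big(\sum_j\Psi(\nabla\omega_j,\nabla\omega_j)-q(A)\Big)\leq C\int(1+|A|)\zeta^2f.
\]
On the other hand, (V3) for $\zeta f$ and Young's inequality give
\[
(1-d)\int q(A)\zeta^2f^2\leq\int\Psi\big(\nabla f,\nabla(\zeta^2f)\big)+f^2\Psi(\nabla\zeta,\nabla\zeta)+C_d\,\zeta^2f^2.
\]
We add these inequalities. As $\varrho-(1-d)f\leq2d$,
\begin{equation}\label{E:schoen}
\int\zeta^2f\big(c\,\varrho^2|\nabla\omega|^2-2d\,q(A)\big)\leq C_d\int f^2|\nabla\zeta|^2+(1+|A|)\zeta^2f.
\end{equation}
Here $\varrho|\nabla\omega|=|A\Pi|$, where $\Pi$ is the projection onto the hyperplane $\nu^\perp\cap e_n^\perp$ of $\nu^\perp$. Since $A$ is symmetric, $A\Pi$ controls all its entries but one diagonal entry, and \eqref{E:trace} controls that one. Thus $|A|^2\leq C(1+\varrho^2|\nabla\omega|^2)$. Fixing $d$ small, we deduce from \eqref{E:schoen} that
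\begin{equation}\label{E:cacc}
\int\zeta^2f|A|^2\,dV\leq C\int_{\{\varrho>\ell\}}\big(\zeta^2+|\nabla\zeta|^2\big)\,dV.
\end{equation}

\emph{Step 2: Iteration.} Let $\ell_j=(1-2^{-j-1})d$, $r_j=\frac12+2^{-j-1}$, $W_j=B_{r_j}\cap\{\varrho>\ell_j\}$ and $y_j=\mu(W_j)$. By \eqref{E:cacc}, $\int_{W_{j+1}}|A|^2\leq C8^jy_j$. Apply \eqref{E:sobolev} to a product of cutoffs in $x$ and $\varrho$ which equals $1$ on $W_{j+2}$ and vanishes outside $W_{j+1}$. This gives
\[
y_{j+2}^{(N-1)/N}\leq C2^j\int_{W_{j+1}}(1+|A|)\,dV\leq C8^jy_j.
\]
Hence $y_{2j}\to0$ if $y_0\leq\delta_0$ is small enough.
\end{proof}

\subsection{Sheeting and the singular set}

\begin{proof}[Proof of Theorem \ref{T:regularity}]
Let $Z$ be the set of points near which \eqref{E:structure} fails. The measure $K^2\mu$ is finite and vanishes on $\Hc^N$-null sets. By the density theorem \cite[Theorem 3.2]{Sim83},
\[
r^{2-N}\int_{B_r(x_0)}K^2\,d\mu\to0\qquad\text{as }r\to0
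\]
for $\Hc^{N-2}$-a.e.\ $x_0$. We show that such an $x_0$ is not in $Z$. By (V4), $P$ oscillates by at most $d/2$ on $B_r(x_0)\cap\{K\leq d^2/(16r)\}$. The rest of the ball has measure $o(r^N)$. Proposition \ref{P:tilt} therefore applies for small $r$. After a rigid motion and a dilation, $x_0=0$ and $\varrho\leq\frac1{10}$ a.e.\ in $B_{1/2}$.

In this ball write $V=V_++V_-$ according to the sign of $\nu_n$. In \eqref{E:stokes}, take $\varphi=\zeta(x)\alpha(\nu)$, with $\alpha=1$ near one polar cap and $\alpha=0$ near the other. It follows that each of $V_\pm$ defines an integer rectifiable current without boundary. By the decomposition theorem \cite[\S27]{Sim83}, each is a sum, without cancellation, of boundaries of nested sets of finite perimeter. Their normals lie in a polar cap. Hence those boundaries which meet $B_{1/8}$ are ordered Lipschitz graphs over $\{|x'|<1/4\}$. There are finitely many of them, since $\mu$ is finite.

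Let $x_n=\gamma(x')$ be one of these graphs. On it, $D\gamma$ equals the even function $-\nu'/\nu_n$. Restrict the approximations given by Proposition \ref{P:approx} to the graph. We find that $\gamma\in W^{2,2}_{\rm loc}$ and that the second fundamental form of the graph is $A$. By (V2), $\gamma$ is a Lipschitz weak solution of the elliptic equation $H_F=h$, so it is smooth \cite{GT}. By the strong maximum principle, graphs through $0$ with the same coorientation coincide. This gives \eqref{E:structure}.
\end{proof}

\section{The anisotropic Allen-Cahn equation}\label{S:AC}

For a solution $u\not\equiv\pm1$, we define
\[
w=F(x,Du),\qquad e=\frac{\ep w^2}2+\frac{S^2}{2\ep},\qquad\xi=\frac{\ep w^2}2-\frac{S^2}{2\ep},\qquad m=\int_Me,
\]
where $S=S(u)$. Thus $\xi$ is the discrepancy, and
\begin{equation}\label{E:elementary}
0\leq e-Sw\leq|\xi|,\qquad|\ep w^2-Sw|\leq2|\xi|,\qquad S\xi\leq\ep w\xi.
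\end{equation}
Where $Du\neq0$, let $\nu=Du/|Du|$ and $\Ac=|D\nu|$, and let $A^u=(D\nu)P$ be the second fundamental form of the level set. Elsewhere put $\Ac=0$. We abbreviate $\ef=e+\ep w^2\Ac$.

\subsection{General critical points}
Since $X\cdot Du=w$, equation \eqref{E:AC} gives, where $Du\neq0$,
\begin{equation}\label{E:Dxi}
X\cdot D\xi=-\ep w^2\Div X-hSw,\qquad\Div X=\tr(\Psi A^u)+\textstyle\sum_jF_{p_jx_j}.
\end{equation}
Also $PD\xi=\ep w^2PD\log w$ and $PD\log|Du|=(D\nu)\nu$. Hence $|D\xi|\leq C\ef$.

\begin{lemma}\label{L:general}
For $0<b\leq1/2$ and every small coordinate ball $B_r$,
\begin{align}
\int_{\{|u|>1-b\}}e&\leq Cbm,\label{E:wells}\\
\int_{B_r}e&\leq C\int_{B_{2r}\setminus B_r}e+Cr(1+m).\label{E:atoms}
\end{align}
\end{lemma}

\begin{proof}
Testing \eqref{E:AC} with $u$ gives $\ep^{-1}\int u^2S\leq Cm+C\int S$. Since $S\leq C(u^2S+S^2)$, this implies $\int S\leq C\ep m$. Testing with $\pm(\pm u-1+b)_+$ then gives $\int_{\{|u|>1-b\}}\ep w^2\leq Cbm$. Moreover $S^2\leq CbS$ on this set. This proves \eqref{E:wells}.

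Testing \eqref{E:AC} with $Y\cdot Du$, for a compactly supported vector field $Y$, gives
\[
\int\big(e-h\Phi(u)\big)\Div Y-\ep w\,Du\cdot(DY)X+\big(\ep wF_x-\Phi(u)Dh\big)\cdot Y=0,
\]
where $F_x=F_x(x,Du)$. Let $Y$ be the position vector of $B_r$, cut off in $B_{2r}$. Since $ne-\ep w^2\geq(n-2)e\geq e$, we obtain \eqref{E:atoms}.
\end{proof}

\subsection{Stable critical points}
In this subsection $u$ is stable in an open subset $U'$ of a chart. For even $F$ and $h=0$, an inequality of the next type is in \cite{DP25}. We need the exact leading coefficients.

\begin{proposition}[$\ep$-stability inequality]
For every Lipschitz $\psi$ with compact support in $U'$,
\begin{equation}\label{E:SZ}
\int\ep|Du|^2\psi^2\sum_la(D\nu_l,D\nu_l)\leq\int\ep|Du|^2\big(a(D\psi,D\psi)+C|\psi||D\psi|\big)+C\int\psi^2e,
\end{equation}
with $C$ independent of $\psi$ and $U'$.
\end{proposition}

\begin{proof}
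Write \eqref{E:AC} as $\Div G_p(x,Du)=f(x,u)$. As $u\in W^{2,2}$, the derivatives $u_l$ weakly solve
\[
\Div(aDu_l+G_{px_l})=f_uu_l+f_{x_l}.
\]
Test this with $\psi^2u_l$, sum over $l$, and insert the result in $Q_u(\psi|Du|)\geq0$. Using $Du_l=\nu_lD|Du|+|Du|D\nu_l$, we get
\[
\int|Du|^2\psi^2\sum_la(D\nu_l,D\nu_l)\leq\int|Du|^2a(D\psi,D\psi)-\sum_lG_{px_l}\cdot D(\psi^2u_l)-\psi^2f_x\cdot Du.
\]
We have $\ep|f_x||Du|\leq Ce$. The only second derivatives on the right occur in $G_{px_l}\cdot Du_l=\partial_l[G_{x_l}(x,Du)]-G_{x_lx_l}$, and an integration by parts removes them.
\end{proof}

Consequently, for each compact $L\subset U'$ and each Borel set $B\subset L$,
\begin{equation}\label{E:L2}
\int_L\ep w^2\Ac^2\leq Cm,\qquad\int_B\ef\leq C\Big(m\int_Be\Big)^{1/2}.
\end{equation}

\begin{proposition}[Discrepancy estimates]
For $\psi\in C^\infty_c(U')$ and $0<b\leq1/2$,
\begin{equation}\label{E:discrepancy}
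\int_{\{|u|>1-b\}}\psi^2w\,\xi_+\leq Cb^{3/2}m,\qquad\int\psi^2w\,\xi\geq-C\ep m,\qquad\int\psi^2|\xi|\leq C\sqrt\ep\,m.
\end{equation}
\end{proposition}

\begin{proof}
The closed set $\{\xi\geq0\}$ lies in $\{Du\neq0\}$, and $\xi_+\leq\ep w^2$. For Lipschitz $\beta$ we thus have the trace inequality
\[
\int\psi^2\beta'(u)\,w\,\xi_+=-\int\beta(u)\Div(\psi^2\xi_+X)\leq C\int_{\spt\psi}|\beta(u)|\,\ef.
\]
Take $\beta(t)=\operatorname{sign}(t)(|t|-1+b)_+$. Then \eqref{E:wells} and \eqref{E:L2} give the first estimate. The choice $\beta(t)=t$ gives $\int\psi^2w\xi_+\leq Cm$.

Next, test \eqref{E:AC} with $\psi^2SS'$ and use $aDu=wX$ and $S''=-3/2$. We find
\[
0\leq Q_u(\psi S)=\int\ep S^2a(D\psi,D\psi)+3\int\psi^2S\xi.
\]
Hence $\int\psi^2S\xi\geq-C\ep^2m$, and \eqref{E:elementary} gives the second estimate. It also gives
\[
\int\psi^2S|\xi|\leq2\ep\int\psi^2w\xi_++C\ep^2m\leq C\ep m.
\]
Together with \eqref{E:wells} for $b=\sqrt\ep$, this proves the third estimate.
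\end{proof}

We now cut away the region where the gradient is small. Fix $b\in(0,1/2]$ and put $c_b=S(1-b)^2/4$. Let $\eta_0$ be smooth and non-decreasing, with $\eta_0=0$ on $(-\infty,-\frac34]$ and $\eta_0=1$ on $[-\frac12,\infty)$. Set
\[
\Gc=\{|u|<1-b,\ \ep\xi>-c_b\},\qquad\eta=\eta_0(\ep\xi/c_b).
\]
Since $\ep^2w^2=S^2+2\ep\xi$ and $|D\xi|\leq C\ef$, we have
\begin{equation}\label{E:good}
C_b^{-1}\leq\ep w\leq C,\qquad|\xi|\leq C_b\ep w^2,\qquad|D\eta|\leq C_b(1+\Ac)\qquad\text{on }\Gc.
\end{equation}
On $\{|u|<1-b,\ \eta\neq1\}$ we have $e+|Du|\leq C_b|\xi|$. By \eqref{E:L2}, \eqref{E:discrepancy} and the Cauchy-Schwarz inequality, for compact $L\subset U'$,
\begin{equation}\label{E:negligible}
\int_{L\cap\{|u|<1-b,\ \eta\neq1\}}(\ef+|Du|)+\int_{L\cap\Gc}|\xi|(1+\Ac)\leq C_b\,\ep^{1/4}m.
\end{equation}
For $\varphi\in C^1_c(U'\times\Sph)$ and $|t|<1-b$, let $J(t)=\int_{\{u=t\}}\varphi(x,\nu)\,\eta\,d\Hc^N$. By \eqref{E:good}, $|\Div(\varphi\eta\nu)|\leq C_b\ep\ef$ on $\Gc$. The divergence theorem between two levels gives
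\begin{equation}\label{E:osc}
\operatorname{osc}J\leq C_b\,\ep m.
\end{equation}

\begin{lemma}\label{L:gap}
There is $m_0>0$ such that, for small $\ep$, every solution $u\not\equiv\pm1$ which is stable in $M$ has $m\geq m_0$.
\end{lemma}

\begin{proof}
Some member $\zeta$ of a fixed finite partition of unity satisfies $\int\zeta e\geq cm$. Take $\varphi=\zeta$ and fix $b$ small. By the coarea formula, \eqref{E:elementary}, \eqref{E:wells} and \eqref{E:negligible}, we have $\int SJ\,dt\geq cm$ for small $\ep$. Then \eqref{E:osc} gives $J(t)\geq cm$ for all $t$. By \eqref{E:L2} and \eqref{E:good}, for some $t$ the integral of $1+\Ac$ over $\{u=t\}\cap\Gc\cap\spt\zeta$ is at most $Cm$. Apply H\"older's inequality and the Michael-Simon inequality to $\zeta\eta$ on this level set. They give $cm\leq J(t)\leq Cm^{1+1/N}$.
\end{proof}

\subsection{The limit-interface}

\begin{theorem}\label{T:admissible}
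Let $\ep_i\to0$, and let $u_i$ be solutions of bounded energy which are stable in $U'$. Suppose that $V^{u_i}\to V$. Then $V$ is admissible in every $U\Subset U'$, with $C_0$ independent of $U$ and $U'$. Moreover, the measures $e\,dx$ converge in $U'$ to the projection of $F(x,\nu)V$.
\end{theorem}

\begin{proof}
We mostly omit the index $i$. The last assertion follows from \eqref{E:elementary} and \eqref{E:discrepancy}.

\emph{Step 1: All levels have the same limit.} By \eqref{E:negligible} and \eqref{E:osc}, $\int\beta(u)\varphi|Du|\to0$ whenever $\beta\in C_c(-1,1)$ has mean zero. Compare a general $\beta$ with a multiple of a truncation of $S$, and use \eqref{E:wells}. We obtain
\begin{equation}\label{E:levels}
\int\beta(u)\,\varphi(x,\nu)\,|Du|\,dx\to V(\varphi)\int\beta\,dt\qquad\text{for all }\beta\in C_c(-1,1).
\end{equation}
By \eqref{E:osc} again, $J\to V(\varphi)$ uniformly in $t$.

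\emph{Step 2: Integrality and \textup{(V4)}.} Take $b=1/2$ and $U\Subset U''\Subset U'$. By the coarea formula, \eqref{E:L2} and \eqref{E:negligible}, there are $t_i$ such that the embedded hypersurfaces $\Sigma_i=\{u_i=t_i\}\cap\Gc\cap U''$ satisfy
\[
\int_{\Sigma_i}(1+\Ac^2)\leq C,\qquad\Hc^N(\Sigma_i\cap\{\eta\neq1\})\to0.
\]
By Step 1, $|\Sigma_i|\to V$ in $U''$.

Let $\varphi\in C^\infty_c(U''\times\Sph;[0,1])$ be supported, in the variable $\nu$, in an open hemisphere. By the coarea formula, the first variation of $\Sigma_i\cap\{\varphi\eta>s\}$ has bounded mass on average over $s\in(0,1)$. By Fatou's lemma, for a.e.\ $s$ this mass is bounded along a subsequence. For a.e.\ $s$, these varifolds converge to the restriction of $V$ to $\{\varphi>s\}$. By Allard's integral compactness theorem \cite[Theorem 6.4]{All72}, this restriction is integral as an unoriented varifold. An open hemisphere contains no antipodal pair, so $V$ is integral as an oriented varifold.

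Corollary \ref{C:two-point} now gives (V4). We apply it with $\chi_i=\zeta\eta$, where $\zeta\in C^\infty_c(U'';[0,1])$ equals $1$ on $U$.

\emph{Step 3: Proof of \textup{(V1)}.} Let $\beta\geq0$ be continuous with compact support in $(-1+b,1-b)$. By \eqref{E:L2}, $A^u$ is locally bounded in $L^2(\beta(u)\eta|Du|\,dx)$. Along a subsequence it has a weak limit $A\in L^2_{\rm loc}(V)$, meaning that
\begin{equation}\label{E:weakA}
\int\beta(u)\,\eta\,\varphi\,A^u\,|Du|\,dx\to\int\beta\,dt\int\varphi A\,dV\qquad\text{for }\varphi\in C_c(U'\times\Sph).
\end{equation}
Apply the tangential divergence theorem to $\varphi\eta$ on each level set, and integrate against $\beta$. The term with $\nabla\eta$ tends to zero by \eqref{E:good} and \eqref{E:negligible}. This gives (V1). Since (V1) determines $A$, the limit does not depend on $\beta$, $b$ or the subsequence. By linearity, \eqref{E:weakA} also holds when $\beta$ changes sign. By \eqref{E:elementary} and \eqref{E:negligible}, it is unaffected by an extra factor $\ep w/S$ on the left.

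\emph{Step 4: Each sheet satisfies its own equation.} Let $\psi\in C^\infty_c(U)$ and $\varphi\in C^1_c(U\times\Sph)$ with $0\leq\varphi\leq\psi^2$. To prove (V2) we must show that
\[
\rho(\varphi):=\int\varphi F\Big(\tr(\Psi A)+\sum_jF_{p_jx_j}+h\Big)dV
\]
vanishes. Fix a small $b$. For $p\in C_c(-1+b,1-b)$ put $j^\varphi(p)=\int\varphi\,p(u)\,w\,\eta\xi$. If $\beta\in C^1_c(-1+b,1-b)$, then by \eqref{E:Dxi},
\begin{align*}
j^\varphi(\beta')&=-\int\beta(u)\Div(\varphi\,\eta\xi\,X)\\
&=\int\varphi\,\beta(u)\,\frac{\partial(\eta\xi)}{\partial\xi}\,(\ep w^2\Div X+hSw)-\int\beta(u)\,\eta\xi\Div(\varphi X).
\end{align*}
By \eqref{E:negligible}, the last term tends to zero, and $\partial(\eta\xi)/\partial\xi$ may be replaced by $\eta$. Steps 1 and 3 now give
\begin{equation}\label{E:jump}
j^\varphi(\beta')\to\rho(\varphi)\int\beta S\,dt=-\rho(\varphi)\int\beta'\Phi\,dt.
\end{equation}

Choose three continuous probability densities with compact support in $(-1+b,1-b)$. Let $p_+\leq2/b$ be supported in $(1-2b,1-b)$, and let $p_-(t)=p_+(-t)$. Let $p_0\leq1$ be even and equal to its maximum on $[-1+2b,1-2b]$. Note that $\Phi(t)+\Phi(-t)=1$ and $s_b:=\int p_+\Phi-\frac12\geq\frac14$. Applying \eqref{E:jump} with $\beta'=p_0-p_\pm$, we find
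\[
j^\varphi(p_0)=j^\varphi(p_\pm)\pm s_b\,\rho(\varphi)+o(1).
\]
Now $\xi\leq\eta\xi\leq\xi_+$. The first estimate in \eqref{E:discrepancy} gives $j^\varphi(p_\pm)\leq C\sqrt b$, with $C$ independent of $b$ and $\varphi$. Choosing the favourable sign,
\[
\limsup j^\varphi(p_0)\leq C\sqrt b-\tfrac14|\rho(\varphi)|.
\]
Adding the same inequality for $\psi^2-\varphi$, we get $\limsup j^{\psi^2}(p_0)\leq C\sqrt b-\frac14|\rho(\varphi)|$. On the other hand, the first two estimates in \eqref{E:discrepancy} give
\[
j^{\psi^2}(p_0)\geq p_0(0)\Big(\int\psi^2w\xi-\int_{\{|u|>1-2b\}}\psi^2w\xi_+\Big)\geq-C\ep-Cb^{3/2}.
\]
Hence $|\rho(\varphi)|\leq C\sqrt b$. Letting $b\to0$ proves (V2).

\emph{Step 5: Proof of \textup{(V3)}.} The form $a(D\psi,D\psi)$ contains the unwanted term $(X\cdot D\psi)^2$. When $F$ is not even, one function of $x$ cannot in general make it vanish for both orientations. We therefore add a corrector inside each layer. Given $\psi\in C^\infty_c(U)$ and $\tau\in C^1_c(-1+b,1-b)$, we test \eqref{E:SZ} with
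\[
\psi_i=\psi-\ep\,\tau(u)\,\eta\,X\cdot D\psi.
\]
Then $\psi_i\to\psi$ uniformly. By \eqref{E:L2}, \eqref{E:good} and \eqref{E:negligible},
\[
D\psi_i=D\psi-(\tau'S)(u)\,\frac{X\cdot D\psi}{F(x,\nu)}\,\nu+o(1)\qquad\text{in }L^2(\ep w^2dx).
\]
By \eqref{E:levels}, \eqref{E:wells} and \eqref{E:discrepancy}, the image of $\ep|Du|^2dx$ under $(x,\nu,u)$ converges to $F^{-1}V\otimes S(t)\,dt$. This determines the limit of the right side of \eqref{E:SZ}.

For the left side, use $\sum_la(D\nu_l,D\nu_l)\geq Fq(A^u)$. Step 3 and the convexity of $q$ show that its lower limit is at least $\int\beta\,dt\int q(A)\psi^2\,dV$, for every $\beta\in C_c(-1,1)$ with $0\leq\beta\leq S$. So it is at least $\int q(A)\psi^2\,dV$.

Since $\int S^{-3}dt=\infty$, the functions in $C_c(-1,1)$ of mean zero are dense in $L^2(S^3dt)$, a space which contains $1/S$. We may thus let $\tau'S\to1$ in $L^2(S\,dt)$. The gradient on the right side then becomes
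\[
Y=D\psi-F^{-1}(X\cdot D\psi)\nu=\nabla\psi-F^{-1}(X\cdot\nabla\psi)\nu.
\]
As $X\cdot Y=0$, we have $F^{-1}a(Y,Y)=\Psi(\nabla\psi,\nabla\psi)$. Also $|Y|\leq C|\nabla\psi|$. This proves (V3).
\end{proof}

\subsection{Solutions of bounded index}

\begin{proof}[Proof of Theorem \ref{T:limit}]
The quantities $m$ are bounded, and $|d\Phi(u_i)|\leq Ce$. Along a subsequence, $V^{u_i}\to V$, $\Phi(u_i)\to\one_\Omega$, and the measures $e\,dv_g$ converge. By \eqref{E:atoms} their limit has no atoms, and hence neither has $\|V\|$.

Let $\Sc$ be the set of points such that, in every ball around the point, $u_i$ is unstable for all large $i$. Instability in $I+1$ disjoint balls contradicts the index bound, so $\#\Sc\leq I$. Near each point outside $\Sc$, Theorem \ref{T:admissible} applies to a further subsequence. This proves (2), and Theorem \ref{T:regularity} gives (3) and the local structure \eqref{E:structure}.

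To finish (1) we check that the graphs $x_n=\gamma_\pm(x')$ in \eqref{E:structure} are ordered when $\theta_\pm\geq1$. Passing to the limit in $D\Phi(u_i)=S\,Du_i$ shows that, locally,
\[
\one_\Omega=\text{const}+\theta_+\one_{\{x_n>\gamma_+\}}-\theta_-\one_{\{x_n>\gamma_-\}}.
\]
If $\gamma_+-\gamma_-$ changed sign, $\one_\Omega$ would take two values differing by $\theta_++\theta_-\geq2$, which is impossible. We take for $\Sigma$ the part of $\spt V$ over $M\setminus Z$, immersed by the bundle projection.

For (4), centre a chart at $x$. There is $r_0$ such that, for each $r\in(0,r_0)$, infinitely many $u_i$ are stable in $B_{r_0}\setminus\overline B_r$. Otherwise we could find $I+1$ disjoint annuli, each unstable for all large $i$. Thus $\Sigma$ is smooth in the punctured ball, and (V1)--(V3) hold there with a fixed $C_0$. Let $\chi_r$ be a cutoff equal to $0$ on $B_r$ and to $1$ outside $B_{2r}$. The area bound gives
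\[
\int|D\chi_r|^2\,d\mu\leq C,\qquad\int|D\chi_r|\,d\mu\to0.
\]
By the first bound and (V3), $A\in L^2(V)$ near $x$. By the second, (V1) extends across $x$. The averages of $\chi_{4^{-j}}$ over long ranges of $j$ have Dirichlet energy tending to zero, so (V3) extends too. Finally, let $\zeta$ be a fixed cutoff equal to $1$ near $x$. Apply Corollary \ref{C:two-point} with the cutoffs $\zeta\chi_r$ to $\Sigma$, each component being repeated $\theta$ times. This gives (V4) near $x$. So $V$ is admissible in a ball around $x$, and Theorem \ref{T:regularity} with $N=2$ shows that $x\notin Z$.
\end{proof}

\section{The min-max construction}\label{S:minmax}

Extend the potential $S(t)^2/(2\ep)-h\Phi(t)$ beyond $[-1,1]$ by its second order Taylor polynomials at $\pm1$. For small $\ep$, the extension is $C^2$, has bounded second derivative in $t$, and increases quadratically with $|t|$ for $|t|>1$. Then $E_\ep$ is $C^1$, coercive and weakly lower semicontinuous on $H^1(M)$. Truncation to $[-1,1]$ does not increase it, and its critical points are solutions. Let $c_\ep$ be the infimum of $\max E_\ep$ over continuous paths in $H^1(M)$ from $-1$ to $1$.

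\subsection{Mountain pass solutions}

\begin{proposition}\label{P:mountain}
We have
\begin{equation}\label{E:width}
\max\Big\{0,-\int_Mh\Big\}<\liminf_{\ep\to0}c_\ep\leq\limsup_{\ep\to0}c_\ep<\infty.
\end{equation}
For small $\ep$ there is a solution $u_\ep$ with $E_\ep(u_\ep)=c_\ep$ and Morse index at most $1$.
\end{proposition}

\begin{proof}
Let $f$ be a Morse function on $M$. Since $n\geq3$, the set $\{|f-t|<\ep\}$ has volume at most $C\ep$. The truncations of $(t-f)/\ep$ to $[-1,1]$ therefore form a path of bounded energy.

Fix a small $s>0$. Every truncated path contains a function $v$ with $\int\Phi(v)=s$, and
\[
E_\ep(v)\geq\int F(x,d\Phi(v))-h\Phi(v).
\]
For such functions of bounded energy, $\Phi(v)$ subconverges as $\ep\to0$ to the indicator of a set of volume $s$. The isoperimetric inequality gives $\liminf c_\ep\geq cs^{N/n}-Cs>0$. Using sets whose complement has volume $s$, we get $\liminf c_\ep>-\int h$ in the same way. Note that $E_\ep(-1)=0$ and $E_\ep(1)=-\int h$.

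Since $E_\ep$ need not be $C^2$, we obtain the index bound by a Galerkin approximation. Fix $\ep$. Let $H_k\subset C^\infty(M)$ be increasing finite-dimensional spaces which contain the constants and have dense union in $H^1$. Let $E^k$ be the functional on $H_k$ obtained by mollifying $G$ on the fibres at scale $1/k$. Its mountain pass values converge to $c_\ep$. A coercive $C^2$ function on a finite-dimensional space with mountain pass geometry has a critical point of index at most $1$ at the mountain pass level \cite[Chapter 10]{Gho93}. Call this point $v_k$.

A subsequence of $v_k$ converges weakly to some $u_\ep$. Test the equation of $v_k$ with $v_k-\tilde v_k$, where $\tilde v_k\in H_k$ and $\tilde v_k\to u_\ep$ in $H^1$. The uniform convexity of $G$ shows that $v_k\to u_\ep$ in $H^1$. Hence $u_\ep$ is a solution with energy $c_\ep$.

We may assume that $dv_k\to du_\ep$ a.e. By Fatou's lemma and the choice of $\Lambda$, $\limsup D^2E^k(v_k)[\phi,\phi]\leq Q_{u_\ep}(\phi)$ for each $\phi$. If $Q_{u_\ep}$ were negative definite on a plane, we could take this plane inside some $H_k$. Then $v_k$ would have index at least $2$ for large $k$.
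\end{proof}

\subsection{A dichotomy}

\begin{lemma}\label{L:descent}
Let $u$ be a solution, and let $v_0\geq u$ satisfy $E_\ep(v_0)<E_\ep(u)$. Then $v_0$ can be joined, within $\{E_\ep<E_\ep(u)\}$, to a solution $v>u$ which is stable in $M$. The same holds with the order reversed.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the path component of $v_0$ in $\{v\geq u,\ E_\ep(v)<E_\ep(u)\}$. A minimizing sequence $v_j$ in $\mathcal C$ subconverges to some $v\geq u$, weakly in $H^1$ and strongly in $L^2$, and $E_\ep(v)\leq\inf_{\mathcal C}E_\ep$. For a large constant $C_\ep$, the functional $E_\ep+C_\ep\|\cdot\|_{L^2}^2$ is convex. So the energy on the segment from $v_j$ to $v$ is at most $E_\ep(v_j)+C_\ep\|v_j-v\|^2_{L^2}$. Hence $v\in\mathcal C$, and $v$ is a local minimizer in the convex set $\{v\geq u\}$.

It follows that $v-u$ is a non-negative supersolution of a linear uniformly elliptic equation with bounded coefficients. It is not identically zero, so $\inf(v-u)>0$ by the weak Harnack inequality. Thus $E_\ep(v+t\phi)\geq E_\ep(v)$ for smooth $\phi$ and small $|t|$. Therefore $v$ is a solution, and Taylor's formula together with $G_{pp}\leq\Lambda g^{-1}$ gives $Q_v\geq0$.
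\end{proof}

\begin{proposition}\label{P:dichotomy}
There are $C_2,r_2>0$ such that, for each small $\ep$, one of the following holds:
\begin{itemize}
\item[(a)] there is a solution $v\not\equiv\pm1$ which is stable in $M$ and has $E_\ep(v)<c_\ep$;
\item[(b)] the solution $u_\ep$ satisfies $\int_{B_r(x)}e\leq C_2r^N$ for all $x\in M$ and $\ep\leq r\leq r_2$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that both fail, with (b) failing for the ball $B_r$. Let $\phi:M\to[-1,1]$ equal $1$ on $B_r$ and $-1$ outside $B_{r+\ep}$, with $|d\phi|\leq C/\ep$. Put $v^+=\max\{u_\ep,\phi\}$ and $v^-=\min\{u_\ep,-\phi\}$. Let $\phi_t$ be the truncation to $[-1,1]$ of $(t-x_1)/\ep$, where $x_1$ is a local coordinate. The functions
\[
v_t=\max\{v^-,\min\{v^+,\phi_t\}\}
\]
form a continuous path from $v^-$ to $v^+$. They equal $u_\ep$ outside $B_{r+\ep}$ and $\phi_t$ on $B_r$. At each point in between, they equal one of $u_\ep$, $\pm\phi$ and $\phi_t$. Hence, if $C_2$ is large,
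\[
E_\ep(v_t)\leq c_\ep-\int_{B_r}e+Cr^N<c_\ep.
\]
By Lemma \ref{L:descent}, $v^+$ can be joined below the level $c_\ep$ to a stable solution greater than $u_\ep$. Since (a) fails, that solution is $1$. Likewise $v^-$ can be joined to $-1$. We have built a path from $-1$ to $1$ on which $E_\ep<c_\ep$, contradicting the definition of $c_\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:existence}]
Suppose first that (a) holds along a sequence $\ep_i\to0$. Apply Theorem \ref{T:limit} with $I=0$ to these stable solutions. Then $\Hc^{n-3}(Z)=0$. The limit is non-zero by Lemma \ref{L:gap} and the last assertion of Theorem \ref{T:admissible}.

Otherwise (b) holds for all small $\ep$. Apply Theorem \ref{T:limit} with $I=1$ to the solutions $u_\ep$. We get $\Hc^{n-3}(Z)=0$ from (3) when $n\geq4$, and from (4) and (b) when $n=3$. If $V$ were zero, then $\Omega$ would be $\emptyset$ or $M$. By (2), a subsequence of $c_\ep$ would then converge to $0$ or to $-\int_Mh$, contrary to \eqref{E:width}. So $\Sigma$ is non-empty in both cases.
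\end{proof}

\end{document}
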